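\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}\newcommand{\BL}{\mathbb L}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bG}{\mathbf G}\newcommand{\bK}{\mathbf K}\newcommand{\bS}{\mathbf S}
\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\bas}{\mathrm{bas}}
\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Adm}{Adm}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\red}{red}
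\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{axiom}[theorem]{Axiom}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-emptiness of strata]{Non-emptiness of strata in the reduction of arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The reduction modulo $p$ of a Shimura variety with parahoric level structure $K$ is expected to carry a map $\Upsilon_K$ to the set
\[
\CC_K=\breve K\Adm(\{\mu\})\breve K/\breve K_\sigma ,
\]
which in the Siegel case records the chain of polarized $p$-divisible groups. Its fibers are the \emph{central leaves}. The \emph{Newton strata}, the \emph{Kottwitz-Rapoport (KR) strata} and the \emph{Ekedahl-Kottwitz-Oort-Rapoport (EKOR) strata} are unions of leaves. Our subject is the surjectivity of $\Upsilon_K$. It implies that all these strata are non-empty, which for Newton strata is the conjecture of Fargues and Rapoport \cite[Conj.~7.1]{R}.

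He and Rapoport \cite{HR} deduced this surjectivity from five axioms. They require integral models at all parahoric levels, together with local model diagrams. Moreover, two of their axioms are themselves existence statements: the minimal KR stratum should meet each connected component (Axiom 3.9), and a leaf should be non-empty as soon as its KR stratum is (Axiom 3.7 b)).

Much is known for Shimura varieties related to abelian varieties. For Newton strata we mention Viehmann/Wedhorn \cite{VW} and Kisin/Madapusi/Shin \cite{KMS}. The axioms were verified for Kisin-Pappas models of Hodge type by Zhou \cite{Zh} and Gleason/Lim/Xu \cite{GLX}. For the stratifications in the case of abelian type, see Shen/Yu/Zhang \cite{SYZ}, Mao/Wu \cite{MW} and Shen/Wu \cite{ShW}.

Beyond abelian type, the non-emptiness results known to us are at hyperspecial level. Bakker/Shankar/Tsimerman \cite{BST} treat the $\mu$-ordinary stratum for large $p$. The work closest to ours is that of Madapusi/Youcis \cite{MY}. They show that all Newton strata of an integral canonical model are non-empty, if such a model exists. They prove the same for Ekedahl-Oort strata and central leaves when the Shimura datum is of pre-abelian type or $p$ is sufficiently large.

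\smallskip

Here we remove all restrictions on the type of the Shimura datum, on $p$, on the group at $p$ and on the parahoric subgroup. We prove two results. The first one needs no integral model. Integral $p$-adic Hodge theory attaches an element of $\CC_K$ to each $\ov\BQ_p$-point of the Shimura variety; we call it the \emph{type} of the point. It is the value of $\Upsilon_K$ at the reduction of the point, whenever the latter makes sense.

\smallskip
\noindent(Theorem \ref{thm:generic}) \emph{Every geometric connected component of every Shimura variety with parahoric level structure contains, for every $c\in\CC_K$, a Zariski dense set of potentially crystalline points of type $c$.}
\smallskip

The second result concerns a single flat integral model. We assume that it carries the $p$-adic shtuka, which is what defines the strata, and that points whose Galois representations have good reduction extend to it. We assume nothing about its singularities, about other levels, or about the existence of points in any stratum.

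\smallskip
\noindent(Theorems \ref{thm:main} and \ref{thm:lift}, Corollary \ref{cor:closure}) \emph{For any such model, $\Upsilon_K$ is surjective. Hence all Newton, KR and EKOR strata are non-empty. In each of the three stratifications, the closure of a stratum meets every stratum with smaller index.}
\smallskip

This applies to every canonical model in the sense of Pappas/Rapoport \cite{PR}. Along the way we show that the Hodge-Tate period map of an arbitrary Shimura variety is surjective.

The proof takes place in the generic fiber. Over the basic stratum of the flag variety, we show that the Hodge-Tate period map is proper and open. Since this stratum is connected \cite{GL}, it lies in the image. Using Hecke operators, we show next that basic points have potentially good reduction at all primes simultaneously. The basic locus therefore lies in a compact set on which reduction is defined. The image of that set in the flag variety is closed and dense, hence everything. This reverses the usual order, in which the fibers of the period map are described by means of the special fiber \cite{CS}.

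Let us say what is not proved. We do not construct integral models. Also, for a model which is not proper, we obtain the conclusions on each connected component of the special fiber \emph{which meets the basic locus}. Such components always exist, but to show that there are no others we need a compactification, as in \cite[Rem.~3.10]{HR}. Finally, the first result uses the relative $p$-adic monodromy theorem from the recent preprint of Du \cite{Du}; the second does not.

The paper is organized as follows. Section \ref{s:rec} contains the local facts that we need. In section \ref{s:ax} we fix the global notation and state our two axioms. Section \ref{s:basic}, on the basic locus, is the core of the paper. In section \ref{s:strata} we prove the results on integral models, and in section \ref{s:generic} the result without a model. In section \ref{s:ver} we check the axioms for canonical models.

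\section{Recollections on shtukas and on the flag variety}\label{s:rec}

Let $G$ be a connected reductive group over $\BQ_p$ with Lie algebra $\fg$, let $K=\CG(\BZ_p)$ be a parahoric subgroup, and let $\{\mu\}$ be a conjugacy class of minuscule cocharacters with field of definition $E$. We take the notation $\breve K$, $\breve I$, $W_K$, ${}^K\tilde W$, $\Adm(\{\mu\})$, $B(G,\{\mu\})$ and the sign of $\mu$ from \cite{HR}. Put $k=\ov\BF_p$, $L=\breve E$ and $C=\BC_p$. The letter $C'$ denotes a complete algebraically closed non-archimedean field, and $\Gamma_F$ denotes the absolute Galois group of a field $F$.

For a quasi-compact and quasi-separated rigid space $V$, viewed as an adic space, let $[V]$ be the set of rank one points with the Berkovich topology. It is compact, and it is the maximal Hausdorff quotient of $|V|$. If $V$ has a formal model, then the preimage of a \emph{closed} subset of the special fiber under the reduction map $\red$ is \emph{open} in $[V]$.

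\subsection{Shtukas}
Let $\Sht$ be the v-stack over $\Spd O_E$ of $\CG$-shtukas with one leg bounded by $\mu$, cf.\ \cite[\S2.4]{PR}. By a \emph{Frobenius torsor} over a perfectoid ring $A$ we mean a $\CG$-torsor over $W(A^\flat)$ with a Frobenius isomorphism away from the leg. We use the following facts.

\smallskip
\noindent(S1) If $A$ is a perfect $k$-algebra, or $A=O_{C'}$ with $C'$ of characteristic zero, then shtukas over $\Spd A$ are equivalent to Frobenius torsors over $A$ (\cite[\S\S2.3, 2.4]{PR}, \cite{Gu}). The isomorphism classes in $\Sht(k)$ form the set $\CC_K$, and similarly over any algebraically closed extension of $k$ \cite{AGLR}.

\smallskip
\noindent(S2) For $C'$ of either characteristic, Frobenius torsors over $O_{C'}$ are equivalent to shtukas over $C'$ (Fargues, Kedlaya, Ansch\"utz; see \cite[Thms.~13.2.1, 14.2.1]{SW}, \cite[Prop.~2.4.6]{PR}). Thus a shtuka over $C'$ has a reduction to the residue field of $C'$, which we call its \emph{type}. If $b$ represents the type, then the $G$-bundle on the Fargues-Fontaine curve attached to the shtuka is $\CE_b$. We call $[b]$ the \emph{Newton class}.

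\smallskip
\noindent(S3) The morphism $\Sht\to\Spd O_E$ is quasi-separated \cite[\S3]{DHKZ}. This is used only in Theorem \ref{thm:lift}.

\subsection{The flag variety}
The generic fiber of $\Sht$ is $[\Fl/K]$, where $\Fl$ is the adic flag variety over $E$ parametrizing the modifications $\CE_y$ of the trivial $G$-bundle with the given relative position \cite[\S2.5]{PR}. The Newton class defines a decomposition of $\Fl$ into locally closed subsets $\Fl^{[b]}$, for $[b]\in B(G,\{\mu\})$, which are stable under generization and specialization. The basic stratum $\Fl^\bas$ is open \cite[\S3.5]{CS}.

\begin{theorem}[{cf. \cite[Thm.~1.1]{GL}}]\label{thm:GL}
The open subset $\Fl^\bas_C$ of $\Fl_C$ is connected and dense.\qed
\end{theorem}

The theorem is stated in loc.~cit.\ for $p$-adic period domains. Twisting by $\CE_b$, for $b$ basic, identifies $\Fl^\bas$ with a period domain for the inner form $J_b$ of $G$.

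For $y\in\Fl(C')$, let $\fp_y$ and $\fn_y$ be the Lie algebras of the stabilizer of $y$ and of its unipotent radical.

\begin{lemma}\label{lem:nilp}
If $\fn_y$ contains a non-zero element $N$ of the $\BQ_p$-vector space $\fg$, then $y\notin\Fl^\bas$.
\end{lemma}

\begin{proof}
Complete $N$ to an $\mathfrak{sl}_2$-triple $(N,H,N')$ over $\BQ_p$. Let $\lambda$ be the cocharacter with derivative $H$, and let $\fg=\bigoplus\fg_i$ be its grading. Since $\mu$ is minuscule, we have $[N,\fg]\subset\fp_y$, $(\ad N)^2\fg\subset\fn_y$ and $(\ad N)^3=0$. Hence $H\in\fp_y$, so that $\lambda$ fixes $y$, and $\fg_2=(\ad N)^2\fg\subset\fn_y$.

Let $B=B^+_{\rm dR}(C')$, with uniformizer $\xi$. The fixed point scheme of $\lambda$ is smooth, so $y$ lifts to a $B$-point $\tilde y$ fixed by $\lambda$. Then $\fn_{\tilde y}$ is a graded direct summand of $\fg\otimes B$, and it contains $\fg_2$ by Nakayama's lemma. The bundle $\ad\CE_y$ is the modification of $\fg\otimes\CO$ given by the lattice
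\[
\xi^{-1}\fn_{\tilde y}+\fp_{\tilde y}+\xi(\fg\otimes B).
\]
So $N\in\fg_2$ is a non-zero section of $\ad\CE_y$ with a zero. If $y$ were basic, then $\ad\CE_y$ would be a trivial bundle, whose non-zero sections have no zeros.
\end{proof}

\subsection{Local Shimura varieties}
For $[b]\in B(G,\{\mu\})$, let $\CM_b$ be the v-sheaf over $\Spd O_L$ of shtukas in $\Sht$ with an isomorphism between their $G$-bundle and $\CE_b$. Its generic fiber $M_b$ is a smooth rigid space over $L$ of the same dimension as $\Fl$ \cite[Lect.~23--25]{SW}. It carries a $K$-torsor $M_{b,\infty}$, whose associated local systems are de Rham. The map $M_{b,\infty}\to\Fl_L^{[b]}$ is a torsor under the automorphism group of $\CE_b$. This group is an extension of $J_b(\BQ_p)$ by a cohomologically smooth group \cite[\S III.5]{FS}, so the map is universally open.

There is a specialization map from $\CM_b$ to the affine Deligne-Lusztig variety $X(\{\mu\},b)_K$, which is given by the reduction in (S2). We use:

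\smallskip
\noindent(S4) The formal completion of $\CM_b$ at a $k$-point, i.e., the subsheaf of points specializing to it, is open in $\CM_b$, and its generic fiber is dense in it (\cite{Gl}, \cite[Rem.~3.3.7, Prop.~3.4.1]{PR}).

\begin{lemma}\label{lem:type}
Let $c\in\CC_K$, with Newton class $[b]$. There is a non-empty $K$-stable open subset $\Fl^c$ of $\Fl^{[b]}_C$ all of whose $C$-points have type $c$.
\end{lemma}

\begin{proof}
Choose $b$ to be a representative of $c$, so that the base point lies in $X(\{\mu\},b)_K$. Let $T\subset M_{b,C}$ be the generic fiber of the formal completion at this point. By (S4) it is open and non-empty. Let $\Fl^c$ be the image in $\Fl_C^{[b]}$ of the preimage of $T$ in $M_{b,\infty,C}$. The type of a $C$-point of $\Fl^c$ becomes isomorphic to $c$ over an algebraically closed extension of $k$. Isomorphisms of $G$-isocrystals do not change under such an extension \cite[\S1]{RR}, so the type is $c$.
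\end{proof}

\section{Two axioms on integral models}\label{s:ax}

\subsection{The set-up}
Let $(\bG,\{h\})$ be a Shimura datum, with Shimura varieties of dimension $d$. Fix a place above $p$ of the reflex field, with completion $E$. Let $G=\bG_{\BQ_p}$ and let $\bK=K^pK$, with $K^p$ neat and $K$ parahoric. As in \cite{PR}, we assume that $\mathbf Z(\BQ)$ is discrete in $\mathbf Z(\BA_f)$, where $\mathbf Z$ is the center. This ensures that the invariants take values in $G$ and not in a central quotient; see Remark \ref{rem:center} for the general case.

Let $\Sh_\bK$ be the Shimura variety over $E$. The limit $\wt\Sh$ over all levels is a $\bK$-torsor over $\Sh_\bK$, with complex points $\bG(\BQ)\backslash(\{h\}\times\bG(\BA_f))$. An element of $\bG(\BQ)$ is determined by its component at $p$. Hence $\bG(\BA_f^p)$ acts freely on the geometric points of $\wt\Sh$.

\begin{lemma}\label{lem:riemann}
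Let $\ell$ be any prime. A holomorphic map from the punctured disc to $\Sh_\bK(\BC)$ with trivial monodromy in $\bG(\BQ_\ell)$ extends to the disc.
\end{lemma}

\begin{proof}
A component of $\Sh_\bK(\BC)$ is the quotient of a bounded symmetric domain by a subgroup of $\bG(\BQ)$ acting freely. So the map lifts to the domain. The lift extends by Riemann's theorem, with values in the domain by the maximum principle.
\end{proof}

Let $F$ be a finite extension of $E$ or of $L$, and let $x\in\Sh_\bK(F)$. A geometric point $\tilde x$ of $\wt\Sh$ above $x$ defines a representation
\[
\rho_x=(\rho_{x,p},\rho_x^p)\colon\Gamma_F\to K\times K^p,\qquad \gamma\tilde x=\tilde x\rho_x(\gamma).
\]

Let $S$ be the adic space of $\Sh_\bK$, and let $S_\infty\to S$ be the $K$-torsor of infinite level at $p$, viewed as a diamond. The local system $\BL_\tau$ attached to a representation $\tau$ of $G$ is de Rham \cite{LZ}, and the associated filtered connection is the automorphic one \cite{DLLZ}. In particular, the Kodaira-Spencer map of the adjoint local system is injective on each tangent space of $S$. These local systems define a shtuka $S\to\Sht$ \cite[\S4.1]{PR}, or equivalently the $K$-equivariant \emph{Hodge-Tate period map}
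\[
\pi\colon S_\infty\to\Fl .
\]
It is invariant under the Hecke operators away from $p$. We write $\bar\pi\colon|S_C|\to|\Fl_C|/K$ for the induced continuous map, and $S^\bas\subset S$ for the open subset where the Newton class is basic.

By (S2), every $x\in S(C)$ has a type in $\CC_K$. For $x\in\Sh_\bK(F)$, the Newton class is that of the $G$-isocrystal underlying $D_{\rm pst}(\rho_{x,p})$, cf.\ \cite[Ch.~10]{FF}.

\subsection{The axioms}
Let $\bS$ be a flat separated $O_E$-scheme of finite type with generic fiber $\Sh_\bK$, and put $Sh_K=\bS\otimes k$. The generic fiber of the $p$-adic completion $\wh\bS$ is a quasi-compact open subset $U\subset S$.

\begin{axiom}[Existence of the shtuka]\label{ax:sht}
The shtuka on $U$ extends to a morphism $\wh\bS^\diamondsuit\to\Sht$.
\end{axiom}

\begin{axiom}[Extension of points with good reduction]\label{ax:ext}
Let $F/E$ be finite and let $x\in\Sh_\bK(F)$. If $\rho_{x,p}$ is crystalline and $\rho_x^p$ is unramified, then $x\in\bS(O_F)$.
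\end{axiom}

By Axiom \ref{ax:sht} and (S1), the perfection of $Sh_K$ carries a Frobenius torsor. We obtain the map
\[
\Upsilon_K\colon Sh_K(k)\to\CC_K .
\]
There are surjective maps from $\CC_K$ to $\Adm(\{\mu\})_K$, to $\Adm(\{\mu\})^K\cap{}^K\tilde W$ and to $B(G,\{\mu\})$; see \cite[Thm.~6.1]{HR} for the second and \cite[Thm.~A]{He} for the third. They define the strata $KR_{K,w}$, $EKOR_{K,x}$ and $S_{K,[b]}$. Using all geometric points, we regard these as subsets of the scheme $Sh_K$. The Newton strata are locally closed \cite[Thm.~3.6]{RR}. By (S1) and (S2),
\begin{equation}\label{eq:comp}
\text{the type of a point of $\bS(O_{C'})$ is the Frobenius torsor at its reduction.}
\end{equation}

Some condition like Axiom \ref{ax:ext} is necessary, since one could otherwise delete a closed stratum from $\bS$.

\section{The basic locus}\label{s:basic}

In this section no integral model is used.

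\subsection{Properness}

\begin{lemma}\label{lem:basic}
{\rm a)} Every connected component of $S_C$ meets $S_C^\bas$.

{\rm b)} If $x\in S^\bas(F)$, with $F$ finite over $E$ or $L$, then $\rho_{x,p}$ is potentially crystalline.
\end{lemma}

\begin{proof}
a) We use special points, as in \cite{KMS}. By weak approximation there is a maximal torus $\mathbf T\subset\bG$ which is elliptic at $p$ and through which some $h$ factors. The special points $[h,g]$, for $g\in\bG(\BA_f)$, meet all components. Over a finite extension, their $p$-adic representations factor through a conjugate of $\mathbf T(\BQ_p)$. The Newton cocharacter is thus a $\BQ_p$-rational fractional cocharacter of an elliptic torus. Hence it is central.

b) The representation is de Rham, hence potentially semistable. Its adjoint isocrystal is isoclinic, so the relation $N\varphi=p\varphi N$ forces $\ad N=0$. Since $N$ is nilpotent, $N=0$.
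\end{proof}

\begin{proposition}\label{prop:proper}
The morphism $\pi\colon S^\bas_\infty\to\Fl^\bas$ is proper.
\end{proposition}

\begin{proof}
It is partially proper, because $S_\infty$ is partially proper over $E$ and $\Fl$ is separated. It remains to prove quasi-compactness, and we may work over $C$.

Let $S^{\rm tor}$ be a smooth toroidal compactification. We recall from \cite{DLLZ} and \cite[\S2.2, Thm.~4.2.1]{RC} that $S_\infty$ extends to a pro-Kummer-\'etale $K$-torsor $S^{\rm tor}_\infty$ with unipotent monodromy along the boundary. The Hodge-Tate filtrations of the sheaves $\BL_\tau\otimes\wh\CO$ extend, and they define an extension of $\pi$ to $S_\infty^{\rm tor}$. Their graded pieces are Tate twists of pull-backs of vector bundles on $S^{\rm tor}$.

Cover $S^{\rm tor}_\infty$ by finitely many log affinoid perfectoid objects. We obtain an affinoid perfectoid space $P$ with morphisms to $S^{\rm tor}$ and to $\Fl$, whose part over $S$ surjects onto $S_\infty$. The preimage in $P$ of a quasi-compact open subset of $\Fl^\bas$ is quasi-compact. So it suffices to show that a geometric point of $P$ over the boundary has image $y\notin\Fl^\bas$.

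Let $u\in K$ be the monodromy around a branch of the boundary through this point. It is unipotent, and $u\ne1$ by Lemma \ref{lem:riemann}. It preserves the Hodge-Tate filtration $\fn_y\subset\fp_y\subset\fg\otimes C'$ of the fiber of the adjoint local system. It acts trivially on the graded pieces, since these come from $S^{\rm tor}$. Hence $\log u$ is a non-zero element of $\fg\cap\fn_y$, and Lemma \ref{lem:nilp} applies.
\end{proof}

\subsection{Openness}
We need a criterion for a covering to be unramified, in the spirit of Kerz/Schmidt \cite{KS}.

\begin{lemma}\label{lem:kummer}
Let $F/L$ be a finite extension containing a primitive $p$-th root of unity $\zeta$, and let $\fV$ be a strictly semistable formal $O_F$-scheme. A torsor over $\fV_\eta$ under a finite $p$-group which is trivial at every $F$-point extends to an \'etale torsor over $\fV$.
\end{lemma}

\begin{proof}
An \'etale covering of $\fV$ is again strictly semistable. So by induction we may assume that the group has order $p$. By purity of the branch locus, it suffices to check that the covering is unramified at the generic points of the special fiber. Let $\varpi$ be a uniformizer and $v$ the normalized valuation of $F$. We may then assume that $\fV=\Spf R$ is smooth with $R/\varpi$ a domain, and that the covering is given by $T^p=u$ with $u\in R[1/p]^\times=\varpi^\BZ R^\times$. All values of $u$ on $\fV(O_F)$ are $p$-th powers. Dividing by one of them, we may assume that $u\in R^\times$.

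Put $e=p\,v(\zeta-1)$, $U_0=R^\times$ and $U_m=1+\varpi^mR$ for $m>0$. Recall that $a\in F$ is not a $p$-th power if $v(a-1)$ is positive, less than $e$ and prime to $p$. We claim that if $u\in U_m$ with $m<e$, then $u\in U_{m+1}(R^\times)^p$. Write $u=w$ if $m=0$, and $u=1+\varpi^mw$ otherwise. Let $\bar w\in R/\varpi$ be the reduction of $w$.

If $p\nmid m$, then $\bar w$ vanishes at all $k$-points, so $\bar w=0$. Suppose that $p\mid m$. If $d\bar w\neq0$ at some $k$-point, this point has two lifts $z,z'\in\fV(O_F)$ with $v(w(z)-w(z'))=1$. Then $u(z)/u(z')-1$ has valuation $m+1$, which is prime to $p$ and less than $e$. This is impossible. Hence $d\bar w=0$, and $\bar w=\bar s^p$ for some $s\in R$. Dividing $u$ by $s^p$, resp.\ by $(1+\varpi^{m/p}s)^p$, proves the claim.

We may thus assume that $u\in U_e$. The substitution $T=1+(\zeta-1)T'$ now gives an integral equation whose reduction is of Artin-Schreier type, hence \'etale.
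\end{proof}

Let $[b]$ be the basic class, and put $J=J_b(\BQ_p)$, $M=M_b$ and $M_\infty=M_{b,\infty}$. Set
\[
Z_\infty=S^\bas_{\infty,L}\times_{\Fl_L}M_\infty,\qquad Z=Z_\infty/K .
\]
Then $Z\to S^\bas_L$ is the $J$-torsor of isomorphisms of the $G$-bundle with $\CE_b$. There is a morphism $f\colon Z\to M$, and the $K$-torsors $S_\infty$ and $M_\infty$ have the same pull-back $Z_\infty$ to $Z$.

\begin{proposition}\label{prop:open}
The morphism $f$ is quasi-compact and universally open. If $F/L$ is finite and $m\in M(F)$, then an open subgroup of $\Gamma_F$ acts trivially on the set of $C$-points of $f^{-1}(m)$.
\end{proposition}

\begin{proof}
Quasi-compactness follows from Proposition \ref{prop:proper}. Therefore the other two assertions may be checked on the members of an \'etale covering of $Z$. We show that on suitable charts $f$ comes, up to an automorphism, from an \'etale morphism of rigid spaces.

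\smallskip
\emph{Step 1: charts.} Let $J_0\supset J_1\supset\cdots$ be a basis of compact open subgroups of $J$, normal in $J_0$, where $J_0$ is torsion-free and pro-$p$. Then $Z=\varprojlim Z/J_n$, and $Z/J_n$ is a rigid space \'etale over $S_L$. By Hartl's theorem \cite{Ha}, a smooth affinoid has, after a finite extension of the base field, an \'etale covering with a strictly semistable model. Allowing $J_0$ to shrink, we may therefore cover $Z$ by diamonds
\[
\wt V=\varprojlim V_n,\qquad V_n=V\times_{Z/J_0}Z/J_n,
\]
of the following kind. The space $V$ is \'etale over $Z/J_0$. It is the generic fiber of $\Spf R$, which is \'etale over
\[
\Spf O_{F}\langle x_0,\dots,x_r,x_{r+1}^{\pm1},\dots,x_d^{\pm1}\rangle/(x_0\cdots x_r-\varpi).
\]
Here $F$ now denotes a finite extension of $L(\zeta)$ with uniformizer $\varpi$. Finally, $f$ maps $\wt V$ into an affinoid open $W\subset M$ with an \'etale morphism $t\colon W\to\BB^d$ to the closed unit polydisc. Put $\psi=t\circ f$.

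\smallskip
\emph{Step 2: the tower is unramified.} At a classical point of $V$, the $J$-torsor $Z$ becomes trivial over a finite extension, by Lemma \ref{lem:basic} b) and the crystalline comparison isomorphism. So the monodromy of $\wt V\to V$ at this point is a finite subgroup of $J_0$, hence trivial. By Lemma \ref{lem:kummer}, $V_n$ is the generic fiber of a finite \'etale $R$-algebra $R_n$. Let $\wt R$ be the $p$-adic completion of $\varinjlim R_n$.

We have $H^0(\wt V,\wh\CO^+)=\wt R$. Indeed, choose a pro-\'etale Galois covering $\Spa(A,A^+)\to V$ which is affinoid perfectoid, with group $\Gamma$. Then $(A^+)^\Gamma=R$, and the ring in question is $(\wt R\wh\otimes_RA^+)^\Gamma$. The $R$-modules $R_{n+1}/R_n$ are finite projective, so $\wt R$ is a direct summand of a completed free $R$-module, and the equality follows. In particular, $\psi\in\wt R^d$.

\smallskip
\emph{Step 3: the Jacobian.} Let $\partial_1,\dots,\partial_d$ be the derivations of $\wt R$ dual to $d\log x_1,\dots,d\log x_d$. Let $D\psi$ be the matrix of the $\partial_i\psi$, and let $j=\det D\psi$. We claim that $j$ divides a power of $\varpi$.

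Let $\tilde z=(z_n)$ be a closed point of $\Spec\wt R/\varpi$. The completed local rings of the $R_n$ at the $z_n$ all coincide; call this ring $\wh R$. Thus the tube $T$ of $z_0$ lifts to $\wt V$, and $f$ induces a morphism $T\to M_F$. It is a morphism of rigid spaces by \cite[Prop.~10.2.3]{SW}. The adjoint local systems on $S$ and on $M$ have the same pull-back to $T$. The same is then true for the associated filtered connections \cite{LZ, DLLZ}. So a tangent vector of $T$ which is killed by $df$ is killed by the Kodaira-Spencer map of $S$, and must be zero. As $\dim M=d$, the morphism $T\to M_F$ is \'etale.

It follows that $j$ is a unit in $\wh R[1/p]$, say $\varpi^a\in j\wh R$. Modulo $\varpi^{a+1}$, the element $j$ comes from some $R_n$. By faithful flatness of completion, the relation $\varpi^a\in(j,\varpi^{a+1})$ holds in a neighborhood of $\tilde z$. By quasi-compactness it holds everywhere for one value of $a$. Since $\wt R$ is complete, $j$ divides $\varpi^a$.

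\smallskip
\emph{Step 4: Newton's method.} Let $Q$ be a $p$-adically complete flat $O_F$-algebra, and let $z\colon\wt R\to Q$ be a point. For $u\in(1+\varpi Q)^d$, there is by \'etaleness a unique point $uz\equiv z\bmod\varpi$ obtained by multiplying $x_i$ by $u_i$ for $i\geq1$, and $x_0$ by $(u_1\cdots u_r)^{-1}$. This defines a group action. For $\epsilon\in\varpi^sQ^d$ with $s\geq 1$, we have
\begin{equation}\label{eq:taylor}
\psi((1+\epsilon)z)\equiv\psi(z)+D\psi(z)\,\epsilon\mod\varpi^{2s}.
\end{equation}
Indeed, if $\psi$ is replaced by a variable element of $\wt R$, both sides define homomorphisms $\wt R\to Q/\varpi^{2s}$ which agree on the $x_i$ and modulo $\varpi$. We deduce:
\begin{itemize}
\item[$(*)$] if $q\in Q^d$ and $q\equiv\psi(z)\bmod\varpi^{2a+1}$, there is a unique $u\in(1+\varpi^{a+1}Q)^d$ with $\psi(uz)=q$.
\end{itemize}
For the existence, suppose that $q-\psi(z)$ is divisible by $\varpi^{s+a}$, with $s>a$. Then $\epsilon=D\psi(z)^{-1}(q-\psi(z))$ is divisible by $\varpi^s$. Replacing $z$ by $(1+\epsilon)z$ makes the error divisible by $\varpi^{2s}$, hence by $\varpi^{s+a+1}$, and we iterate. For the uniqueness, suppose that $\psi((1+\epsilon)z)=\psi(z)$ with $\varpi^s\mid\epsilon$ and $s>a$. Then \eqref{eq:taylor} gives $\varpi^{2s-a}\mid\epsilon$, and so $\epsilon=0$.

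Choose $n$ and $\psi'\in R_n^d$ with $\psi'\equiv\psi\bmod\varpi^{2a+1}$. Then $\det D\psi'$ also divides $\varpi^a$. Hence $\psi'\colon V_n\to\BB^d$ is \'etale, and $(*)$ holds for $\psi'$ as well. Define $\alpha(z)=uz$ by the condition $\psi'(uz)=\psi(z)$. Exchanging $\psi$ and $\psi'$ gives a map which is inverse to $\alpha$, by the uniqueness in $(*)$. Both maps are functorial in $Q$. We obtain an automorphism $\alpha$ of the diamond $\wt V$ over $F$ such that $\psi$ is the composite
\[
\wt V\xrightarrow{\ \alpha\ }\wt V\longrightarrow V_n\xrightarrow{\ \psi'\ }\BB^d .
\]

\emph{Step 5: conclusion.} These three morphisms are universally open, and hence so is $\psi$. The morphism $\wt V\to W$ is the composite of its graph, which is an open immersion into $\wt V\times_{\BB^d}W$, and of a base change of $\psi$. So it is universally open.

The fiber of $\psi'$ over the classical point $t(m)$ consists of finitely many points. They are rational over a finite extension $F'$ of $F$. Since $O_{F'}$ is strictly henselian, all $C$-points of $\wt V$ above them are $F'$-rational, by Step 2. As $\alpha$ is defined over $F$, the same is true for the $C$-points of $\psi^{-1}(t(m))$. This fiber contains the fiber of $\wt V$ over $m$.
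\end{proof}

\begin{theorem}\label{thm:surj}
Let $V$ be a quasi-compact and quasi-separated rigid space, \'etale over $S_C$, whose image contains a connected component $\Sigma$ of $S^\bas_C$. Let $A\subset[V]$ be the closure of the set of basic points. Then $\bar\pi(A)=[\Fl_C]/K$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:open}, the composite $Z_{\infty,C}\to M_{\infty,C}\to\Fl^\bas_C$ is open. Since $Z_{\infty,C}$ surjects onto $S^\bas_{\infty,C}$, the map $\pi\colon S^\bas_{\infty,C}\to\Fl_C^\bas$ is open. It is closed by Proposition \ref{prop:proper}. By Theorem \ref{thm:GL}, the preimage of $\Sigma$ in $S_{\infty,C}$ therefore maps onto $\Fl_C^\bas$, and $\bar\pi(A)$ is dense in $[\Fl_C]/K$. It is also closed, since $A$ is compact and $[\Fl_C]/K$ is Hausdorff.
\end{proof}

\subsection{Good reduction}

\begin{theorem}\label{thm:good}
Let $F/E$ be finite and let $x\in S^\bas(F)$. After a finite extension of $F$, the representation $\rho_{x,p}$ is crystalline and $\rho_x^p$ is unramified.
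\end{theorem}

\begin{proof}
We write $\rho=\rho_x$, and $I_F$ for the inertia group. By Lemma \ref{lem:basic} b) we may assume that $\rho_p$ is crystalline. Then $x$ lifts to $z\in Z(\breve F)$; put $m=f(z)$.

For $g\in\bG(\BA_f^p)$, let $x_g\in S_\infty(C)$ be the image of $\tilde xg$. Represent $z$ by a pair $(x_1,m_\infty)\in Z_\infty(C)$. Then $\gamma m_\infty=m_\infty\rho_p(\gamma)$ for $\gamma\in I_F$. Since $\pi(x_g)=\pi(x_1)$, the pair $(x_g,m_\infty)$ defines a $C$-point of $f^{-1}(m)$. By Proposition \ref{prop:open}, we may enlarge $F$ so that $I_F$ fixes all these points at once. This means that $\gamma x_g=x_g\rho_p(\gamma)$, that is,
\[
\tilde x\,\rho^p(\gamma)\,g\in\tilde x\,g\,K^p\qquad\text{for all }\gamma\in I_F,\ g\in\bG(\BA_f^p).
\]
The action of $\bG(\BA_f^p)$ is free. Hence $\rho^p(I_F)$ lies in the compact normal subgroup $\bigcap_g gK^pg^{-1}$.

Let $n\in\bG(\BQ_\ell)$ have bounded conjugacy class. Then $n$ centralizes every cocharacter $\lambda$ defined over $\BQ_\ell$, because the entries of $\lambda(t)n\lambda(t)^{-1}$ are bounded Laurent polynomials in $t\in\BQ_\ell^\times$. So $n$ is central if $\bG$ is quasi-split at $\ell$. For any $\ell$, the Jacobson-Morozov theorem shows that $n=1$ if $n$ is unipotent. We apply Grothendieck's monodromy theorem at the finitely many $\ell\neq p$ where $\bG$ is not quasi-split. After enlarging $F$, we get $\rho^p(I_F)\subset\mathbf Z(\BA_f^p)$. Then $\rho^p(\Gamma_F)$ is abelian, and $\rho^p(I_F)$ is a quotient of $O_F^\times$.

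Let $\mathbf D=\bG/\bG_{\rm der}$, and let $\bar\rho$ be the composite of $\rho$ with the map to $\mathbf D(\BA_f)$. The subgroup $\mathbf D(\BQ)$ is discrete. By the reciprocity law for the Shimura variety of $\mathbf D$, there is a continuous homomorphism $r\colon I_F\to\mathbf D(\BQ_p)$ such that $\bar\rho\, r^{-1}$ takes values in $\mathbf D(\BQ)$. Hence $\bar\rho=r$ on an open subgroup of $I_F$. On this subgroup $\rho^p$ takes values in $(\mathbf Z\cap\bG_{\rm der})(\BA_f^p)$, which has finite exponent. As $O_F^\times$ is topologically finitely generated, $\rho^p(I_F)$ is finite.
\end{proof}

\section{Strata in the special fiber}\label{s:strata}

In this section, $\bS$ satisfies Axioms \ref{ax:sht} and \ref{ax:ext}.

\subsection{Non-emptiness}
The points given by Theorem \ref{thm:surj} may have large residue fields. The next lemma allows us to replace them by $C$-points.

\begin{lemma}\label{lem:nbhd}
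Let $V$ be \'etale over $S_C$, with a formal model $\fV$. Let $x\in V$ be a rank one point with $\bar\pi(x)\in\Fl^c/K$. Let $Y$ be a locally closed subset of the special fiber containing $\red(x)$, and assume that all rank one points reducing into $Y$ have the same Newton class. Then $x$ has an open neighborhood all of whose $C$-points reduce into $Y$ and have type $c$.
\end{lemma}

\begin{proof}
After shrinking $\fV$, the set $Y$ is cut out by the reductions of functions $f_1,\dots,f_n$. Choose $r<1$ in $|C^\times|$ with $|f_i(x)|\leq r$ for all $i$, and let $V'$ be the open subset $\{|f_i|\leq r\}$. Its points reduce into $Y$. Hence $\bar\pi$ maps $V'$ into $\Fl_C^{[b]}/K$, where $[b]$ is the Newton class of $c$. Since $\Fl^c$ is open in $\Fl_C^{[b]}$, the preimage of $\Fl^c/K$ in $V'$ is the required neighborhood.
\end{proof}

\begin{theorem}\label{thm:main}
{\rm a)} Every geometric connected component of $\Sh_\bK$ contains a point which specializes to the basic stratum of $Sh_K$.

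{\rm b)} Let $X$ be a connected component of $Sh_K$ which meets the basic stratum. Then
\[
\Upsilon_K(X(k))=\CC_K .
\]
Hence $X$ meets $KR_{K,w}$ for all $w\in\Adm(\{\mu\})_K$, meets $EKOR_{K,x}$ for all $x\in\Adm(\{\mu\})^K\cap{}^K\tilde W$, and meets $S_{K,[b]}$ for all $[b]\in B(G,\{\mu\})$.

{\rm c)} Suppose that $\bS$ is proper, or more generally that $\bS$ is open in a proper $O_E$-scheme $\ov\bS$ such that $\pi_0(Sh_K)\to\pi_0(\ov\bS\otimes k)$ is injective. Then every connected component of $Sh_K$ meets the basic stratum.
\end{theorem}

By a) and b), the map $\Upsilon_K$ is always surjective.

\begin{proof}
By Theorem \ref{thm:good} and Axiom \ref{ax:ext}, all classical points of $S^\bas$ lie in $U$. An inclusion between quasi-compact open subsets of a rigid space can be tested on classical points. Applying this to the affinoid open subsets of $S^\bas$, we get
\begin{equation}\label{eq:incl}
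S^\bas\subset U .
\end{equation}
Now a) follows from Lemma \ref{lem:basic} a) and \eqref{eq:comp}.

For b), let $V\subset U_C$ be the tube of $X$. It is quasi-compact, and open and closed in $U_C$. By flatness, a basic $k$-point of $X$ lifts to a $C$-point of $V$, which is basic by \eqref{eq:comp}. By \eqref{eq:incl}, $V$ contains the whole connected component of $S_C^\bas$ through this point. Let $c\in\CC_K$. By Theorem \ref{thm:surj}, there is a rank one point $x\in V$ with $\bar\pi(x)\in\Fl^c/K$. By \eqref{eq:comp}, Lemma \ref{lem:nbhd} applies with $Y$ the Newton stratum of $X$ containing $\red(x)$. So $V$ has a $C$-point of type $c$. Its reduction is a $k$-point of $X$ with image $c$ under $\Upsilon_K$.

For c), let $X$ be any component, and let $\ov X$ be the component of $\ov\bS\otimes k$ containing it. The tube of $\ov X$ meets $S_C$ in a non-empty open and closed subset. This subset contains a basic point, by Lemma \ref{lem:basic} a). By \eqref{eq:incl}, the reduction of that point lies in $Sh_K\cap\ov X=X$.
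\end{proof}

\subsection{Closure relations}
We fix a component $X$ as in Theorem \ref{thm:main} b). Not only every Frobenius torsor over $k$ occurs on $X$, but also every degeneration of Frobenius torsors.

\begin{theorem}\label{thm:lift}
Let $\mathscr P$ be a Frobenius torsor bounded by $\mu$ over the $k$-algebra $O_{C^\flat}$. There are an extension $C'$ of $C^\flat$ and a point of $X(O_{C'})$ whose Frobenius torsor is isomorphic to the base change of $\mathscr P$.
\end{theorem}

\begin{proof}
Consider the shtuka over $C^\flat$ defined by $\mathscr P$, and choose an isomorphism of its $G$-bundle with some $\CE_b$. We obtain a point $m\in\CM_b(C^\flat)$. The residue field of $C^\flat$ is $k$, so $m$ lies in the formal completion $\wh\CM$ of $\CM_b$ at a $k$-point.

Let $\mathfrak X\subset\wh\bS_{O_L}$ be the open formal subscheme with special fiber $X$. The v-sheaf $\mathfrak X^\diamondsuit$ is quasi-compact over $\Spd O_L$. By (S3), the morphism
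\[
P=\mathfrak X^\diamondsuit\times_{\Sht_{O_L}}\wh\CM\longrightarrow\wh\CM
\]
is quasi-compact. Let $B\subset|\wh\CM|$ be the set of points whose underlying rank one point lies in the image of $|P|$. Let $T\to\wh\CM$ be a morphism from an affinoid perfectoid space. The image of the quasi-compact space $|P\times_{\wh\CM}T|$ in the Berkovich space of $T$ is closed, so the preimage of $B$ in $|T|$ is closed. Hence $B$ is closed.

By Theorem \ref{thm:surj}, applied to the tube of $X$, the set $B$ contains the generic fiber of $\wh\CM$. By (S4), it contains $m$. So there are $C'$ and a point of $X(O_{C'})$ whose shtuka over $C'$ is isomorphic to that of $\mathscr P$. By (S2), the isomorphism extends to the Frobenius torsors over $O_{C'}$.
\end{proof}

Recall from \cite[\S6.5]{HR} that, for $x,x'\in{}^K\tilde W$, one writes $x\preceq_{K,\sigma}x'$ if $vx\sigma(v)^{-1}\leq x'$ for some $v\in W_K$.

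\begin{corollary}\label{cor:closure}
Let all indices run through the sets in Theorem \ref{thm:main} {\rm b)}.

{\rm a)} The set $X\cap S_{K,[b]}\cap\ov{S_{K,[b']}}$ is non-empty if and only if $[b]\leq[b']$.

{\rm b)} The set $X\cap KR_{K,w}\cap\ov{KR_{K,w'}}$ is non-empty if $w\leq w'$.

{\rm c)} The set $X\cap EKOR_{K,x}\cap\ov{EKOR_{K,x'}}$ is non-empty if $x\preceq_{K,\sigma}x'$.
\end{corollary}

\begin{proof}
Let $w\leq w'$ be elements of $\Adm(\{\mu\})^K$, and let $\dot w$ be a representative of $w$. The Schubert variety of $w'$ in the Witt vector affine flag variety has an $O_{C^\flat}$-point with generic point in the open cell and with closed point $\dot w$. Lift it to $g\in G(W(O_{C^\flat})[1/p])$ with reduction $\dot w$, and apply Theorem \ref{thm:lift} to the trivial torsor with Frobenius $g\sigma$. We obtain a point of $X$ whose Frobenius is represented in the Iwahori double coset of $w'$, and which specializes to a point with Frobenius $\dot w$.

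This gives b). Taking $w=vx\sigma(v)^{-1}$ and $w'=x'$ gives c). If $[b]\leq[b']$, there are $\sigma$-straight elements $w\leq w'$ of $\Adm(\{\mu\})$ whose Iwahori double cosets lie in $[b]$ and $[b']$, by results of He recalled in \cite[Thms.~5.1, 5.5]{HR}. This gives one direction of a). The other is \cite[Thm.~3.6]{RR}.
\end{proof}

\begin{remark}
Both axioms are preserved by blowing up a closed subscheme of the special fiber. In this generality one therefore cannot ask that the closure of a KR or EKOR stratum be a union of strata.
\end{remark}

\section{Non-emptiness without an integral model}\label{s:generic}

We now drop the model $\bS$. It provided a quasi-compact set containing $S^\bas$, and the constructibility of the Newton class. We establish substitutes for both.

\subsection{Boundedness of the basic locus}
The following argument is related to the study of potentially good reduction loci by Imai/Mieda \cite{IM}.

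\begin{proposition}\label{prop:bounded}
The basic locus $S^\bas$ is contained in a quasi-compact open subset of $S$.
\end{proposition}

\begin{proof}
Fix $\ell\neq p$. By Theorem \ref{thm:good}, it suffices to find a quasi-compact open subset containing all classical points whose $\ell$-adic representation is potentially unramified. We may shrink $K^p$ so that its image $K_\ell$ in $\bG(\BQ_\ell)$ is a pro-$\ell$ group.

Embed $\Sh_\bK$ as a dense open subset in a projective flat $O_E$-scheme. By \cite[Thm.~6.5]{dJ}, the latter has a regular projective alteration $\mathcal Y$ in which the complement of the preimage $Y$ of $\Sh_\bK$ is a strict normal crossings divisor $\bigcup D_i$. For a geometric point $z$ of $\mathcal Y$, let $I(z)$ be the set of $i$ with $z\in D_i$, and let $t_i$ be a local equation of $D_i$. By Abhyankar's lemma, the $K_\ell$-torsor is given near $z$ by a homomorphism $\BZ_\ell(1)^{I(z)}\to K_\ell$. Let $H_z\subset\BQ^{I(z)}$ be the subspace spanned by those $a\in\BZ^{I(z)}$ for which this homomorphism kills $a\cdot\BZ_\ell(1)$. These homomorphisms are compatible with generization. Hence $H_z$ is constant on the connected components of the strata of $\bigcup D_i$, and only finitely many $H_z$ occur.

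Let $y$ be a classical point of $Y$ with reduction $z$, at which the $\ell$-adic representation is potentially unramified. Normalize the valuation by $v(p)=1$. Then the vector $(v(t_i(y)))_i$ lies in the rational polyhedron
\[
\{a\in H_z\mid a_i\geq0\text{ for all }i,\ \ a_i\leq1\text{ if $D_i$ is vertical}\}.
\]
If all these polyhedra are bounded, then the points $y$ stay at a distance bounded below from the horizontal divisors. They then lie in a quasi-compact subset of $Y^{\rm an}$, and we are done.

Otherwise some $H_z$ contains a non-zero vector $a\geq0$ supported on horizontal divisors. We may assume that $a$ is integral and that $a\cdot\BZ_\ell(1)$ is killed. The component through $z$ of the intersection of these divisors has a generic point of characteristic zero. So, after choosing $\ov E\simeq\BC$, we find a holomorphic disc in $\mathcal Y(\BC)$ which meets the $D_i$ only at its center, with multiplicities $a_i$. The induced map from the punctured disc to $\Sh_\bK(\BC)$ has trivial $\ell$-adic monodromy and does not extend. This contradicts Lemma \ref{lem:riemann}.
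\end{proof}

\begin{corollary}\label{cor:HT}
The preimage in $S_{\infty,C}$ of any connected component of $S_C$ maps onto $\Fl_C$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:basic} a), Proposition \ref{prop:bounded} and Theorem \ref{thm:surj}, the image contains all rank one points. It is stable under specialization, since $\pi$ is partially proper.
\end{proof}

\subsection{Semistable coverings}
We use two results on local systems over a complete discretely valued $p$-adic field with perfect residue field.

\begin{theorem}\label{thm:du}
{\rm a) (cf.\ \cite[Thm.~1.4]{Du})} Let $\BL$ be a de Rham $\BQ_p$-local system on a smooth rigid space. Every point has an open neighborhood with a finite \'etale covering on which $\BL$ is semistable at all classical points.

{\rm b) (cf.\ \cite[Thm.~1.1]{GY})} A $\BZ_p$-local system on the generic fiber of a semistable formal scheme which is semistable at all classical points is associated with a locally free log $F$-isocrystal on the special fiber.\qed
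\end{theorem}

Part b) of the next proposition is a variant of the rigidity theorems of Diao/Yao \cite{DY}.

\begin{proposition}\label{prop:sst}
Let $W\subset S$ be a quasi-compact open subset. There are a finite extension $F/L$, a quasi-compact strictly semistable formal $O_F$-scheme $\fV$ and an \'etale surjection $\fV_\eta\to W_F$ with the following properties.

{\rm a)} There is a constructible function $\delta\colon|\fV_k|\to B(G,\{\mu\})$ such that each rank one point $x$ has Newton class $\delta(\red(x))$.

{\rm b)} Let $z\in\fV(k)$. Suppose that every irreducible component of $\fV_k$ through $z$ contains a point at which $\delta$ is basic. Then the $p$-adic representation of every classical point with reduction $z$ is crystalline.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:du} a) to a faithful representation of $G$, and then Hartl's theorem \cite{Ha}. We obtain $\fV$ such that all $\BL_\tau$ are semistable at all classical points of $\fV_\eta$. By Theorem \ref{thm:du} b), $\BL_\tau$ is associated with a log $F$-isocrystal $\CF_\tau$. Let $D_i$ be the irreducible components of $\fV_k$, with local equations $t_i$. The fiber of $\CF_\tau$ at a geometric point $z$ is an isocrystal with residue operators $N_i$, for the $D_i$ through $z$, such that $N_i\varphi=p\varphi N_i$.

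a) Let $x\in\fV(O_{C'})$, and let $k'$ be the residue field of $C'$. By the comparison isomorphism, the vector bundle on the Fargues-Fontaine curve attached to $x$ and $\tau$ is that of the $\varphi$-module obtained by evaluating $\CF_\tau$ on $A_{\rm cris}(O_{C'})$. By \cite[\S11.1]{FF}, its slopes are determined by the reduction to $W(k')[1/p]$, which is the fiber of $\CF_\tau$ at $\red(x)$. The Newton polygon of this fiber is a constructible function of $\red(x)$, by Grothendieck's specialization theorem applied on the strata of $\bigcup D_i$. The Newton polygons for finitely many $\tau$ separate the elements of the finite set $B(G,\{\mu\})$, so a) follows.

b) Let $\CF$ belong to the adjoint representation. Let $D_i$ pass through $z$. By constructibility it contains a closed point $z_0$ at which $\delta$ is basic. The fiber of $\CF$ at $z_0$ is isoclinic, so all residue operators vanish at $z_0$.

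Lift an affine open subset of $D_i$ to a smooth formal $W(k)$-scheme, with $t_i=0$ and with the other $t_j$ among the coordinates. On the generic fiber, $\CF$ gives a vector bundle with an integrable logarithmic connection, and $N_i$ is a horizontal endomorphism. The residues are nilpotent, because of the Frobenius structure. So a horizontal endomorphism which vanishes at a point vanishes identically, as one sees from the terms of lowest degree in its Taylor expansion. Since $D_i$ is connected, $N_i$ vanishes on all of $D_i$.

The monodromy operator at a classical point $x$ with reduction $z$ is, up to normalization, $\sum_iv(t_i(x))N_i$. It is therefore zero in the adjoint representation, and hence zero.
\end{proof}

\subsection{Points of given type}

\begin{theorem}\label{thm:generic}
Let $S^0$ be a connected component of $S_C$, and let $c\in\CC_K$. There is a non-empty open subset of $S^0$ all of whose $\ov E$-points are potentially crystalline and of type $c$. In particular, the $\ov\BQ$-points with these properties are Zariski dense in $S^0$.
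\end{theorem}

\begin{proof}
Choose $W\supset S^\bas$ by Proposition \ref{prop:bounded}, and then $\fV$ by Proposition \ref{prop:sst}. Let $V$ be the preimage of $S^0$ in $\fV_\eta\times_FC$. By Lemma \ref{lem:basic} a), its image contains a connected component of $S_C^\bas$. By Theorem \ref{thm:surj}, there is a point $x\in[V]$ in the closure of the set of basic points such that $\bar\pi(x)\in\Fl^c/K$.

Let $\ov Y$ be the closure of $\red(x)$ in $\fV_k$. Its preimage in $[V]$ is an open neighborhood of $x$, and so it contains a basic point. Hence $\delta$ is basic at some point of $\ov Y$. Let $Y\subset\ov Y$ be a dense open subset on which $\delta$ is constant, and which meets only those irreducible components of $\fV_k$ that contain $\ov Y$. By Proposition \ref{prop:sst} b), all classical points reducing into $Y$ are crystalline.

By Lemma \ref{lem:nbhd}, $x$ has an open neighborhood $V'\subset V$ whose $C$-points reduce into $Y$ and have type $c$. The image of $V'$ in $S^0$ is open. Each of its $\ov E$-points lifts to a $C$-point of $V'$, which is a classical point of $\fV_\eta$ by \'etaleness. This proves the first assertion. The second follows because $\ov\BQ$-points are dense in $S(C)$ for the $p$-adic topology.
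\end{proof}

\begin{remark}\label{rem:center}
If $\mathbf Z(\BQ)$ is not discrete, the local systems and the shtuka are by definition pulled back from the Shimura variety of the central quotient $\bG^c$, for which the assumption holds, cf.\ \cite{LZ}. The morphism to that Shimura variety is finite \'etale. So Corollary \ref{cor:HT} and Theorem \ref{thm:generic} hold for every Shimura datum, with $\CC_K$ formed for $\bG^c$.
\end{remark}

\section{Verification of the axioms for canonical models}\label{s:ver}

We list three classes of models to which section \ref{s:strata} applies.

\smallskip
\noindent(i) \emph{Canonical models in the sense of Pappas/Rapoport} \cite[Conj.~4.2.2]{PR}. These are systems $(\bS_{K^pK})_{K^p}$ of normal flat models, subject to three conditions. The first says that
\[
(\varprojlim\nolimits_{K^p}\Sh_{K^pK})(R[1/p])=(\varprojlim\nolimits_{K^p}\bS_{K^pK})(R)
\]
for every discrete valuation ring $R$ of mixed characteristic over $O_E$. If $\rho_x^p$ is unramified, then $x$ lifts to the left-hand side for $R$ the strict henselization of $O_F$. This gives Axiom \ref{ax:ext}. The second condition is the extension of the shtuka, which gives Axiom \ref{ax:sht}. The third condition describes the completed local rings, and we do not need it. So for these models, whatever the Shimura datum, Axiom 3.7 b) of \cite{HR} and the non-emptiness of the minimal KR stratum are consequences of Theorem \ref{thm:main}. Under the hypothesis of part c) of that theorem, so is the full Axiom 3.9.

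\smallskip
\noindent(ii) \emph{Integral canonical models in the sense of Madapusi/Youcis} \cite{MY}, when they are schemes. Here $K$ is hyperspecial. By definition, the completion of the model carries an aperture extending the $p$-adic local system, and the associated shtuka gives Axiom \ref{ax:sht}. Also by definition, all crystalline points extend, which gives Axiom \ref{ax:ext}. Hence all central leaves and all Ekedahl-Oort strata of such a model are non-empty, without the assumption that the datum is of pre-abelian type or that $p$ is large.

\smallskip
\noindent(iii) \emph{Proper models.} Here Axiom \ref{ax:ext} is automatic. As soon as the shtuka extends to a proper flat model, every connected component of its special fiber meets every central leaf.

\end{document}
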